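\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
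\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Complete asymptotic expansions\\ for the extremes of rough Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pickands' theorem gives the leading term of the probability that a non-differentiable
stationary Gaussian field exceeds a high level. We extend it to an asymptotic expansion of
all orders, on boxes of any dimension and for every index $\alpha\in(0,2)$. The expansion has
the form of the Gaussian kinematic formula for smooth fields, with Hermite functions of
fractional order. It applies to Mat\'ern, powered exponential and fractional
Ornstein--Uhlenbeck covariances. Following Berglund and Blessing, we use a supremum estimate
for mean-square H\"older continuous processes to work on small blocks. On a block, the laws
to be compared can be mutually singular. We show that the law of the maximum nevertheless
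depends smoothly on the mean and the covariance. We also obtain a complete expansion of the
ruin probability for fractional Brownian motion, for every Hurst index.
\end{abstract}

\noindent{\small 2020 {\it Mathematics Subject Classification.\/} 60G15, 60G60, 60G70, 60G22.}

\noindent{\small{\it Keywords and phrases.\/} Gaussian extremes, Pickands' theorem,
asymptotic expansions, Gaussian kinematic formula, fractional Brownian motion.}

\section{Introduction}

Significance thresholds for scan statistics, ruin and overflow probabilities, and exit
problems for equations with fractional noise all lead to the probability that a Gaussian
field exceeds a high level. Let $X$ be a centred stationary Gaussian field on $\R^d$ with
covariance $r(t)=1-|t|^\alpha+o(|t|^\alpha)$ as $t\to0$, and $r(t)<1$ for $t\neq0$. By a theorem of
Pickands~\cite{Pickands}, extended to fields in~\cite{QW}, every box $D$ satisfies
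\begin{equation}\label{eq:pickands}
\fP\Bigl\{\sup_D X>u\Bigr\}=|D|\,\cH_\alpha\,u^{2d/\alpha}\,\Psi(u)\,[1+o(1)]
\qquad\text{as }u\to\infty\;.
\end{equation}
Here $\Psi$ is the tail of the standard normal density $\varphi$, and $\cH_\alpha$ is
Pickands' constant.

For smooth fields, for which $\alpha=2$, the lower-order terms are known. Through the work of
Piterbarg~\cite{P}, Sun~\cite{Sun}, and Taylor, Takemura and Adler~\cite{TTA}, the probability equals
\begin{equation}\label{eq:GKF}
\sum_{j=0}^d\cL_j(D)\rho_j(u)+\cO\bigl(\e^{-(1+c)u^2/2}\bigr)\;,
\end{equation}
where the $\cL_j$ are normalised intrinsic volumes, $\rho_0=\Psi$, and $\rho_j/\varphi$ is the
Hermite polynomial of degree $j-1$; see~\cite{Adler,AT,AW}. The proofs count critical points
or use tube formulas, and neither is available for $\alpha<2$. In that case the standard tool is
the double-sum method~\cite{P}, which yields the leading term. This term has been found for
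ever larger classes of fields, see~\cite{ISN,Novikov} for recent examples, and the constant
$\cH_\alpha$ has been studied closely~\cite{DY,Harper}. A few processes with $\alpha=1$ can be
solved explicitly, such as the Ornstein--Uhlenbeck process and Slepian's
process~\cite{Slepian61}. To our knowledge, a second term in~\eqref{eq:pickands} has not been obtained for any
$\alpha\in(0,2)$ other than $1$.

We find the expansion to all orders. Suppose that $1-r$ has an expansion at the origin in homogeneous
functions of degrees $\alpha=\beta_0<\beta_1<\dots$, and that the spectral measure is not too
small at high frequencies. Our first main result, Theorem~\ref{thm:box}, states that
\begin{equation}\label{eq:intro}
\fP\Bigl\{\sup_{[0,T_1]\times\dots\times[0,T_d]}X>u\Bigr\}
\sim\sum_{J\subset\{1,\dots,d\}}\Bigl(\prod_{i\in J}T_i\Bigr)\sum_{\nu}\cL_{J,\nu}\,
\rho_{2|J|/\alpha-\nu}(u)
\end{equation}
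in the sense of asymptotic series, where $\nu$ runs over the finite sums of the numbers
$2(\beta_j-\alpha)/\alpha$. Thus~\eqref{eq:GKF} has an analogue for rough fields, in which a
face of dimension $j$ contributes at the fractional order $2j/\alpha$. For the fractional
Ornstein--Uhlenbeck process with Hurst index $H<\frac12$, the second term is explicit
(Corollary~\ref{cor:second}). Our second main result, Theorem~\ref{thm:curved}, gives a complete
expansion for the crossing of a curved boundary. It applies to the supremum of fractional
Brownian motion (fBm) with negative drift, which is the workload in Norros' storage
model~\cite{Norros}. The leading term for this quantity is due to Narayan~\cite{Narayan} and to
H\"usler and Piterbarg~\cite{HP}.

Our starting point is the approach of Berglund and Blessing~\cite{BB} to equations driven by
fBm. They cut time into short blocks, apply on each block a supremum estimate of Piterbarg
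which involves only the maximal variance and a mean-square H\"older bound, and treat SPDEs by
summing over modes. We apply the same estimate to the field $X(s)+X(t)$. This reduces the
problem to blocks of side $(u^{-2}\log u)^{1/\alpha}$, up to a constant factor, with a relative error
which is an arbitrary power of $u^{-1}$. On such a block, the rescaled field is a small perturbation of a
self-similar one. The difficulty is that the two laws may be mutually singular, as happens for
$r(t)=\e^{-|t|^\alpha}$ with $\alpha\leq\frac12$, so that there is no density to expand. We
decompose the perturbation into localised modes and show that, at each scale, very few of
them can influence the maximum. This gives the main new ingredient,
Theorem~\ref{thm:smooth}.

Several ideas are borrowed. Conditioning on one value of the field and rescaling is Pickands'
method, and interpolating between covariances goes back to Slepian~\cite{Slepian62}. The
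Laplace transform used in Section~\ref{sec:stat} is the Wills functional, see~\cite{Vitale}.
Lemma~\ref{lem:lnd} is a form of local nondeterminism, see~\cite{Pitt}. Counting the modes that can affect the
outcome is modelled on the use of pivotal sites in percolation~\cite{Russo}.

Some questions remain. We do not show that the series converge, and in general we have no
closed form for their coefficients, just as none is known for $\cH_\alpha$. It would also be
interesting to treat domains with curved boundaries, and manifolds.

Section~\ref{sec:prelim} introduces the class of fields and the supremum estimate.
Section~\ref{sec:pert} contains the smoothness of the law of the maximum. We
prove~\eqref{eq:intro} in Section~\ref{sec:stat}, and turn to curved boundaries and fBm in
Section~\ref{sec:curved}.

\section{Rough stationary Gaussian fields}
\label{sec:prelim}

The letters $C,c$ denote positive constants that may change from line to line. They never
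depend on the parameters $u$, $\ell$ and $\theta$ used below.

\begin{definition}
Let $X$ be a centred stationary Gaussian field on $\R^d$, with continuous paths and covariance
$r$ satisfying $r(0)=1$. We call $X$ admissible of index $\alpha\in(0,2)$ if the following holds.
\begin{itemize}
\item[(A1)] There are exponents $\alpha=\beta_0<\beta_1<\dots$ tending to infinity, and
functions $g_j\in\cC^2(\R^d\setminus\{0\})$, positively homogeneous of degree $\beta_j$, such
that $r$ is $\cC^2$ in a punctured neighbourhood of $0$ and
\[
\partial^i\Bigl(1-r-\sum_{j<n}g_j\Bigr)(t)=\cO\bigl(|t|^{\beta_n-|i|}\bigr)
\qquad\text{as }t\to0
\]
for all $n$ and all multi-indices with $|i|\leq2$.
\item[(A2)] For some $\xi_0\geq1$, the spectral measure of $X$ is bounded below by
$c|\xi|^{-d-\alpha}\dd\xi$ on $\{|\xi|\geq\xi_0\}$.
\end{itemize}
We set $\nu_j=2(\beta_j-\alpha)/\alpha$, and write $\cN$ for the set of finite sums of the
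$\nu_j$, repetitions being allowed. It contains $0$ and is locally finite.
\end{definition}

\begin{remark}
The covariances $\e^{-|t|^\alpha}$, whose spectral density is a stable density, and the
Mat\'ern covariances, with spectral density proportional to $(1+|\xi|^2)^{-(d+\alpha)/2}$, are
admissible. So is the normalised stationary fractional Ornstein--Uhlenbeck process of Hurst index
$H=\alpha/2$. Its spectral density is proportional to $|\xi|^{1-2H}/(1+\xi^2)$, and
$r(t)=\cosh t-\sum_{j\geq0}|t|^{2H+2j}/\Gamma(2H+2j+1)$.
\end{remark}

From now on $X$ is admissible. By (A1) and (A2), on every bounded set we have
\begin{equation}\label{eq:holder}
c|t|^\alpha\leq1-r(t)\leq C|t|^\alpha\;.
\end{equation}
Let $Z$ be the continuous centred Gaussian field with covariance
$\sC_*(s,t)=g_0(s)+g_0(t)-g_0(s-t)$, which is the scaling limit of the increments of $X$. For
$T\in(0,\infty)^d$ we write $[0,T]=\prod_i[0,T_i]$ and
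\[
M_T=\sup_{[0,T]}X\;,\qquad \cH(T)=\E\sup_{t\in[0,T]}\e^{Z(t)-g_0(t)}\;.
\]
The Pickands constant of $X$ is $\cH=\lim_{S\to\infty}S^{-d}\cH(S,\dots,S)$. It equals
$\cH_\alpha$ if $g_0(t)=|t|^\alpha$.

The supremum estimate on which~\cite{BB} relies is the one-dimensional case of the following
result, see~\cite[Theorems~D.4 and~8.1]{P}.

\begin{theorem}\label{thm:piterbarg}
Let $\zeta$ be a continuous centred Gaussian field on $[-R,R]^m$ with
$\E(\zeta_s-\zeta_t)^2\leq G|s-t|^\alpha$. There is a constant $K_0=K_0(m,R,G,\alpha)$ such
that, if $\sigma\geq1$ and $\Var\zeta_t\leq\sigma^2$ on a set $A\subset[-R,R]^m$, then
\[
\fP\Bigl\{\sup_A\zeta>u\Bigr\}\leq K_0\,u^{2m/\alpha}\,\e^{-u^2/(2\sigma^2)}
\qquad\text{for all }u\geq1\;.
\]
\end{theorem}

\begin{remark}
The uniformity in $A$ and $\sigma$ can be checked directly. Cover $A$ by
$\cO(u^{2m/\alpha})$ cubes of side $u^{-2/\alpha}$. On each piece, Dudley's bound gives
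$\E\sup\zeta\leq C/u$, and the Borell--TIS inequality bounds the probability by
$C\e^{-u^2/(2\sigma^2)}$.
\end{remark}

\begin{lemma}[Distant exceedances]\label{lem:pair}
For $R\geq1$ there are $C>0$ and $c\in(0,1]$ with the following property. For $\ell\in(0,1]$
and $u\geq1$, the probability $\Delta(\ell,u)$ that $X>u$ at two points of $[-R,R]^d$ at
distance at least $\ell$ satisfies
\[
\Delta(\ell,u)\leq Cu^{4d/\alpha}\exp\bigl\{-(1+c\ell^\alpha)u^2/2\bigr\}\;.
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:piterbarg} at level $2u$ to $\zeta(s,t)=X(s)+X(t)$ and
$A=\{|s-t|\geq\ell\}$. By~\eqref{eq:holder}, we may take $\sigma^2=4(1-c\ell^\alpha)$ with
$c\leq\frac12$.
\end{proof}

We use the Sobolev norm $\|h\|_*^2=\int|\hat h(\xi)|^2(1+|\xi|^2)^{(d+\alpha)/2}\dd\xi$. A
change of variables shows that
\begin{equation}\label{eq:scale}
\|\ell^{\alpha/2}h(\cdot/\ell)\|_*\leq\|h\|_*\qquad\text{for }0<\ell\leq1\;.
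\end{equation}

\begin{lemma}\label{lem:lnd}
There are $\delta_0,A>0$ such that, for every $h\in\cC^\infty_c(\R^d)$ and every finitely
supported signed measure $\mu$ on $\{|t|\leq\delta_0\}$,
\[
\Bigl(\int h\dd\mu\Bigr)^2\leq A^2\|h\|_*^2\,\Var\int X\dd\mu\;.
\]
\end{lemma}

\begin{proof}
Let $I^2=\int_{|\xi|\geq\xi_0}|\hat\mu|^2|\xi|^{-d-\alpha}\dd\xi$ and
$m=\sup_{|\xi|\leq\xi_0}|\hat\mu|$. By (A2), the variance is at least $cI^2$. Choose $\delta_0$
and $\chi\in\cC_c^\infty$, equal to $1$ on $\{|t|\leq\delta_0\}$, such that $\|\chi\|_{L^1}$
times the volume of $\{|\xi|\leq\xi_0\}$ is at most $\frac12$. We have
$\hat\mu=(2\pi)^{-d}\hat\chi*\hat\mu$. Splitting the convolution at radius $\xi_0$ and using the
Cauchy--Schwarz inequality on the outer part gives $m\leq\frac12m+CI$. Hence
$\int|\hat\mu|^2(1+|\xi|^2)^{-(d+\alpha)/2}\dd\xi\leq CI^2$, and the claim follows from
Parseval's identity and the Cauchy--Schwarz inequality.
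\end{proof}

Finally, the Hermite function of real order $k$ is
\begin{equation}\label{eq:rho}
\rho_k(u)=\frac1{2\pi\mathrm i}\int_{a-\mathrm i\infty}^{a+\mathrm i\infty}
p^{k-1}\e^{p^2/2-pu}\dd p\;,
\end{equation}
which does not depend on $a>0$. For integers $k\geq0$ it is the function
in~\eqref{eq:GKF}. Taking $a=u>0$ gives
$\rho_k(u)=\varphi(u)\int(u+\mathrm is)^{k-1}\varphi(s)\dd s$, so that
\begin{equation}\label{eq:rho_exp}
\rho_k(u)\sim u^{k-1}\varphi(u)\Bigl[1-\frac{(k-1)(k-2)}{2u^2}+\dots\Bigr]\;,
\end{equation}
an asymptotic series in $u^{-2}$. Taking $a=\frac12$ gives $|\rho_k(u)|\leq C\e^{-u/2}$ on $\R$. By
Fourier inversion,
\begin{equation}\label{eq:rho_laplace}
p\,\e^{-p^2/2}\int_\R\e^{pu}\rho_k(u)\dd u=p^k\qquad\text{for }p>0\;.
\end{equation}

\section{Perturbations of the law of the maximum}
\label{sec:pert}

We work on the cube $Q=[1,3]^d$, and set $Q^+=(\frac12,\frac72)^d$.

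\begin{definition}
A covariance $\sC$ on $Q$ is $A$-nondegenerate if
\begin{equation}\label{eq:nondeg}
\Bigl(\int h\dd\mu\Bigr)^2\leq A^2\|h\|_*^2\iint\sC\dd\mu\dd\mu
\end{equation}
for all $h\in\cC_c^\infty(Q^+)$ and all finitely supported signed measures $\mu$ on $Q$.
\end{definition}

This property is preserved by convex combinations and by pointwise limits. Throughout this
section, $\Gamma\subset Q$ is a finite set, and $Y$ is a Gaussian vector in $\R^\Gamma$ with an
arbitrary mean and an $A$-nondegenerate covariance $\sC$. For a Borel function
$f:\R\to[-1,1]$ we set
\[
F(y)=f\Bigl(\max_{t\in\Gamma}y(t)\Bigr)\;,\qquad G(h)=\E F(Y+h)\;,\qquad y,h\in\R^\Gamma\;.
\]
No constant in this section depends on $\Gamma$, on $f$, or on the mean of $Y$. The constants depend
on $\sC$ only through $A$.

By~\eqref{eq:nondeg}, the matrix $\sC$ is invertible on $\R^\Gamma$, and
$\langle h,\sC^{-1}h\rangle\leq A^2\|h\|_*^2$ for $h\in\cC_c^\infty(Q^+)$. The Cameron--Martin
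formula then has two standard consequences for such functions. For $p>1$ and any Borel set
$B$, H\"older's inequality gives
\begin{equation}\label{eq:CM1}
\fP\{Y+h\in B\}\leq\exp\Bigl\{\frac{A^2\|h\|_*^2}{2(p-1)}\Bigr\}\,\fP\{Y\in B\}^{1/p}\;.
\end{equation}
Moreover $G$ is smooth, and its directional derivatives satisfy
\begin{equation}\label{eq:CM2}
\sup_{\R^\Gamma}|\partial_{h_1}\cdots\partial_{h_n}G|\leq C_n\prod_{l=1}^n\|h_l\|_*\;.
\end{equation}

\subsection{Localised perturbations}

Fix a nonnegative $\chi\in\cC_c^\infty((-1,1)^d)$ with $\sum_{x\in\Z^d}\chi(\cdot-x)=1$. For
$x\in2^{-j}\Z^d$, let $\chi_{j,x}(t)=\chi(2^j(t-x))$. The modes of level $j\geq4$ are
\[
e_\lambda=
\begin{cases}
2^{-j\alpha/2}\chi_{j,x}\;, & j=4,\ \lambda=(j,x)\;,\\
2^{-j\alpha/2}\chi_{j,x}\,\chi_{j-1,x'}\;, & j>4,\ \lambda=(j,x,x')\;.
\end{cases}
\]
We keep only those that do not vanish identically on $Q$, and call their index set
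$\Lambda_j$. Then $|\Lambda_j|\leq C2^{jd}$. Fix also $\bar\chi\in\cC_c^\infty((-2,2)^d)$, with
values in $[0,1]$ and equal to $1$ on $[-1,1]^d$, and let
$\bar e_\lambda(t)=2^{-j\alpha/2}\bar\chi(2^j(t-x))$. These functions have the following
properties.
\begin{itemize}
\item We have $0\leq e_\lambda\leq\bar e_\lambda\leq2^{-j\alpha/2}$, and
$\bar e_\lambda=2^{-j\alpha/2}$ on $\supp e_\lambda$.
\item Each point lies in $\supp\bar e_\lambda$ for at most $C$ indices $\lambda\in\Lambda_j$.
\item Both $e_\lambda$ and $\bar e_\lambda$ lie in $\cC_c^\infty(Q^+)$, and
$\|e_\lambda\|_*+\|\bar e_\lambda\|_*\leq C$. This follows from~\eqref{eq:scale}, because they
are rescaled translates of finitely many functions.
\end{itemize}

By~\eqref{eq:CM2}, each term of the following sum is bounded by a constant. The sum has up to $C2^{ndj_n}$ terms,
but it is hardly larger than this bound for a single term.

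\begin{proposition}\label{prop:pivotal}
For $n\geq1$ and $\delta>0$ there is a constant $C$ such that, for all
$4\leq j_1\leq\dots\leq j_n$,
\[
\sum_{\lambda_1\in\Lambda_{j_1}}\cdots\sum_{\lambda_n\in\Lambda_{j_n}}
\bigl|\partial_{e_{\lambda_1}}\cdots\partial_{e_{\lambda_n}}G(0)\bigr|\leq C\,2^{\delta j_n}\;.
\]
\end{proposition}

\begin{proof}
Fix $p>1$. Let $\sN\leq C2^{ndj_n}$ be the number of tuples
$\boldsymbol\lambda=(\lambda_1,\dots,\lambda_n)$, and let $\eta_l=2^{-j_l\alpha/2}$, which is
nonincreasing in $l$.

\emph{Step 1: from derivatives to differences.} For $a\in[0,1]^n$ and
$S\subset\{1,\dots,n\}$, set $v_l=a_le_{\lambda_l}$, $v_S=\sum_{l\in S}v_l$ and
\[
D_{\boldsymbol\lambda}(a)=\sum_{S}(-1)^{n-|S|}G(v_S)\;.
\]
The derivative to be estimated is
$d_{\boldsymbol\lambda}=\partial_{a_1}\cdots\partial_{a_n}D_{\boldsymbol\lambda}(0)$.
By~\eqref{eq:CM2}, the derivatives of $D_{\boldsymbol\lambda}$ of any given order are bounded
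uniformly in $\boldsymbol\lambda$. Let $m>n$ and $0<\varepsilon\leq1$. On $[0,\varepsilon]^n$,
the function $D_{\boldsymbol\lambda}$ is therefore within $C\varepsilon^m$ of its Taylor
polynomial of degree less than $m$. All norms on these polynomials are equivalent, so
\[
\varepsilon^n|d_{\boldsymbol\lambda}|\leq
C\bigl(\varepsilon^{-n}\|D_{\boldsymbol\lambda}\|_1+\varepsilon^m\bigr)\;,
\]
where $\|\cdot\|_1$ is the norm of $L^1([0,1]^n)$. Taking
$\varepsilon^{m+n}=2^{-n}\|D_{\boldsymbol\lambda}\|_1\leq1$ and $m$ large gives
$|d_{\boldsymbol\lambda}|\leq C\|D_{\boldsymbol\lambda}\|_1^{1/p}$. By H\"older's inequality,
\begin{equation}\label{eq:step1}
\sum_{\boldsymbol\lambda}|d_{\boldsymbol\lambda}|\leq C\,\sN^{1-1/p}
\Bigl(\sup_{a\in[0,1]^n}\sum_{\boldsymbol\lambda}|D_{\boldsymbol\lambda}(a)|\Bigr)^{1/p}\;.
\end{equation}
From now on $a$ is fixed.

\emph{Step 2: only modes close to the maximum matter.} For $q>0$, let $A_l(q)$ be the set of
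$y\in\R^\Gamma$ for which there exist $S\subset\{1,\dots,l-1\}$ and
$t\in\Gamma\cap\supp e_{\lambda_l}$ with
\begin{equation}\label{eq:near}
(y+v_S)(t)\geq\max(y+v_S)-q\eta_l\;.
\end{equation}
This set depends only on $\lambda_1,\dots,\lambda_l$. Suppose that
$\sum_S(-1)^{n-|S|}F(y+v_S)\neq0$. Then for each $l$ there is a set $S'\not\ni l$ such that
$\max(y+v_{S'}+v_l)\neq\max(y+v_{S'})$. Since $0\leq v_l\leq\eta_l$, some
$t\in\Gamma\cap\supp e_{\lambda_l}$ satisfies $(y+v_{S'})(t)\geq\max(y+v_{S'})-\eta_l$. For
$i>l$ we also have $0\leq v_i\leq\eta_l$. Removing these indices from $S'$ shows that
$y\in A_l(n)$. Consequently,
\begin{equation}\label{eq:step2}
\sum_{\boldsymbol\lambda}|D_{\boldsymbol\lambda}(a)|\leq2^n\,\Sigma_n(n)\;,\qquad
\Sigma_m(q):=\sum_{\lambda_1,\dots,\lambda_m}\fP\Bigl\{Y\in\bigcap_{l\leq m}A_l(q)\Bigr\}\;.
\end{equation}

\emph{Step 3: counting.} Let $1\leq m\leq n$ and $y\in\bigcap_{l\leq m}A_l(q)$. Choose $S$ and
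$t$ satisfying~\eqref{eq:near} for $l=m$, and put $y'=y+(q+1)\bar e_{\lambda_m}$. Since
$0\leq\bar e_{\lambda_m}\leq\eta_l$ for $l<m$, we have
\begin{itemize}
\item[(i)] $y'\in\bigcap_{l<m}A_l(2q+1)$.
\end{itemize}
Furthermore $(y'+v_S)(t)>\max(y+v_S)$, while $y'=y$ outside $\supp\bar e_{\lambda_m}$. Hence
\begin{itemize}
\item[(ii)] every maximiser of $y'+v_S$ lies in $\supp\bar e_{\lambda_m}$.
\end{itemize}
Let $B(S,\lambda_1,\dots,\lambda_m)$ be the set of all $y'$ satisfying (i) and (ii).
Applying~\eqref{eq:CM1} with $h=(q+1)\bar e_{\lambda_m}$ yields
\[
\fP\Bigl\{Y\in\bigcap_{l\leq m}A_l(q)\Bigr\}\leq
C_q\sum_{S\subset\{1,\dots,m-1\}}\fP\{Y\in B(S,\lambda_1,\dots,\lambda_m)\}^{1/p}\;.
\]
Given $y'$, $S$ and $\lambda_1,\dots,\lambda_{m-1}$, property (ii) holds for at most $C$
indices $\lambda_m$. Thus, for each $S$, the probabilities $\fP\{Y\in B\}$ add up to at most
$C\Sigma_{m-1}(2q+1)$, where $\Sigma_0=1$. By H\"older's inequality,
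\[
\Sigma_m(q)\leq C_q\,\sN^{1-1/p}\,\Sigma_{m-1}(2q+1)^{1/p}\;.
\]
Iterating gives $\Sigma_n(n)\leq C\,\sN^{n(1-1/p)}$. Together with~\eqref{eq:step1}
and~\eqref{eq:step2}, this bounds the sum by $C\,\sN^{(n+1)(1-1/p)}$. It remains to take $p$
close to $1$.
\end{proof}

\subsection{H\"older perturbations}

Fix $\beta\in(\alpha,2)$ with $\beta\neq1$. Let $\cW$ be the space of pairs $w=(m,K)$ with
$m\in\cC^\beta(Q^+)$ and $K\in\cC^\beta(Q^+\times Q^+)$ symmetric. Its norm $\|w\|$ is the sum of the
two H\"older norms.

\begin{theorem}[Smoothness of the law of the maximum]\label{thm:smooth}
Let $Y$ have mean $m_0$ and $A$-nondegenerate covariance $\sC$. There are $n$-linear forms
$B_n$ on $\cW$, depending only on $\Gamma$, $f$, $\sC$ and, continuously, on $m_0$, such that
\begin{equation}\label{eq:forms}
|B_n(w_1,\dots,w_n)|\leq C_n\prod_{i=1}^n\|w_i\|\;,
\end{equation}
and the following holds. If $w=(m,K)\in\cW$, and $Y'$ is Gaussian with mean $m_0+m$ and
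$A$-nondegenerate covariance $\sC+K$, then for every $N\geq1$
\begin{equation}\label{eq:taylor}
\Bigl|\E F(Y')-\sum_{n<N}\frac1{n!}B_n(w,\dots,w)\Bigr|\leq C_N\|w\|^N\;.
\end{equation}
The constants $C_n$ depend only on $n$, $d$, $\alpha$, $\beta$ and $A$.
\end{theorem}

\begin{proof}
For $w=(m,K)$, consider the differential operator
\[
L(w)=\sum_{t\in\Gamma}m(t)\partial_t+\frac12\sum_{s,t\in\Gamma}K(s,t)\partial_s\partial_t
\]
on $\R^\Gamma$, and define $B_n(w_1,\dots,w_n)=L(w_1)\cdots L(w_n)G(0)$.

We first expand $m$ and $K$ in modes. The functions $\Pi_jm=\sum_xm(x)\chi_{j,x}$ converge to
$m$ on $Q$, and
\[
\Pi_jm-\Pi_{j-1}m=\sum_{x,x'}\bigl[m(x)-m(x')\bigr]\chi_{j,x}\,\chi_{j-1,x'}\;.
\]
Only points $x,x'\in Q^+$ with $|x-x'|\leq C2^{-j}$ contribute on $Q$. We have
$|m(x)-m(x')|\leq C\|w\|\,|x-x'|^{\beta/2}$. The same bound holds for $K$ in each variable, and
\[
|K(x,y)-K(x',y)-K(x,y')+K(x',y')|\leq C\|w\|\,|x-x'|^{\beta/2}|y-y'|^{\beta/2}\;.
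\]
Indeed, if $|x-x'|\leq|y-y'|$, the left-hand side is at most $C\|w\|\,|x-x'|^\beta$ for
$\beta<1$, and at most $C\|w\|\,|x-x'|\,|y-y'|^{\beta-1}$ for $\beta>1$. With
$\kappa=(\beta-\alpha)/2>0$, we obtain the absolutely convergent expansions
\[
m=\sum_\lambda m_\lambda e_\lambda\;,\qquad
K=\sum_{\lambda,\lambda'}K_{\lambda\lambda'}\,e_\lambda\otimes e_{\lambda'}
\]
on $Q$ and $Q\times Q$. Here $|m_\lambda|\leq C\|w\|2^{-\kappa j}$ and
$|K_{\lambda\lambda'}|\leq C\|w\|2^{-\kappa(j+j')}$ for $\lambda\in\Lambda_j$ and
$\lambda'\in\Lambda_{j'}$.

Insert these expansions in $B_n$, order the levels, and apply
Proposition~\ref{prop:pivotal} with $\delta=\kappa/2$. This gives
\[
|B_n(w_1,\dots,w_n)|\leq C\prod_{i=1}^n\|w_i\|\;\sum_{k=n}^{2n}\;\sum_{j_1\leq\dots\leq j_k}
2^{-\kappa(j_1+\dots+j_k)}\,2^{\kappa j_k/2}\;,
\]
and the sum is finite, which proves~\eqref{eq:forms}.

For $\tau\in[0,1]$, let $Y_\tau$ be Gaussian with mean $m_0+\tau m$ and covariance
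$\sC+\tau K$, which is $A$-nondegenerate. Let $G_\tau(h)=\E F(Y_\tau+h)$. Differentiating the
Gaussian density gives $\partial_\tau G_\tau=L(w)G_\tau$. Hence
$\partial_\tau^nG_\tau(0)=L(w)^nG_\tau(0)$, which is bounded by $C_n\|w\|^n$ by~\eqref{eq:forms}
for $Y_\tau$. Taylor's formula in $\tau$ yields~\eqref{eq:taylor}.
\end{proof}

\begin{remark}
The Cameron--Martin formula needs perturbations with $\frac\alpha2+\frac d2$ derivatives in
$L^2$. The proof above uses only slightly more than $\frac\alpha2$ H\"older derivatives in each
variable, which is the regularity of the sample paths.
\end{remark}

\section{The stationary case}
\label{sec:stat}

We expand the Laplace transform and the tail of $M_T$ in parallel. Set
\[
P_0(T;u)=\E\,\e^{uM_T-u^2/2}\;,\qquad P_1(T;u)=\frac u{\varphi(u)}\,\fP\{M_T>u\}\;,
\]
and $\cN_0=\cN$, $\cN_1=\cN+\{0,2,4,\dots\}$. The index $\iota\in\{0,1\}$ distinguishes the two
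cases. The side $\ell$ of a block is parametrised by
\begin{equation}\label{eq:theta}
\theta=u\,\ell^{\alpha/2}\;,\qquad\text{that is}\qquad\ell=(\theta/u)^{2/\alpha}\;.
\end{equation}

\subsection{Small boxes}

\begin{proposition}[Expansion on a block]\label{prop:block}
Let $\iota\in\{0,1\}$ and $\omega\in\{1,2\}^d$. There are constants $C_1,\ell_0>0$, and numbers
$c^\omega_\nu(\theta)$ for $\nu\in\cN_\iota$ and $\theta\geq1$, such that for every $N$
\begin{equation}\label{eq:block}
\Bigl|P_\iota(\ell\omega;u)-\sum_{\nu<N}c^\omega_\nu(\theta)u^{-\nu}\Bigr|
\leq C_N\,\e^{C_1\theta^2}u^{-N}+C\e^{-\theta^2}
\end{equation}
whenever $\theta\geq1$ and $\ell\leq\ell_0$. Moreover,
$c^\omega_0(\theta)=\cH(\theta^{2/\alpha}\omega)+\cO(\e^{-\theta^2})$.
\end{proposition}

\begin{proof}
Let $Q_\omega=\prod_i[1,1+\omega_i]\subset Q$, and define
\[
\gamma_\ell(t)=\ell^{-\alpha}\bigl[1-r(\ell t)\bigr]\;,\qquad
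Z_\iota(t)=\ell^{-\alpha/2}\bigl[X(\ell t)-r(\ell t)^\iota X(0)\bigr]\;.
\]
The covariance of $Z_\iota$ is
\[
\sC_\iota(s,t)=\gamma_\ell(s)+\gamma_\ell(t)-\gamma_\ell(s-t)
-\iota\,\ell^\alpha\gamma_\ell(s)\gamma_\ell(t)\;.
\]
By stationarity, we may replace the box $[0,\ell\omega]$ by $\ell Q_\omega$. We claim that
\begin{equation}\label{eq:repr}
P_\iota(\ell\omega;u)=\int_\R\e^{y-\iota y^2/(2u^2)}\,
\fP\Bigl\{\sup_{Q_\omega}\Bigl[Z_\iota-\theta\gamma_\ell
-\frac y\theta\bigl(1-\iota\ell^\alpha\gamma_\ell\bigr)\Bigr]>0\Bigr\}\dd y\;.
\end{equation}
For $\iota=1$, condition on $X(0)=u-y/u$ and use that $Z_1$ is independent of $X(0)$. For
$\iota=0$, changing the measure by the density $\e^{uX(0)-u^2/2}$ gives
$P_0=\E\exp\sup_{Q_\omega}(\theta Z_0-\theta^2\gamma_\ell)$, which is~\eqref{eq:repr}.

\emph{Step 1: truncation.} For $\ell_0$ small, we have
$1-\iota\ell^\alpha\gamma_\ell\geq\frac12$ on $Q$. By~\eqref{eq:holder}, the variance and the
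mean-square H\"older constant of $Z_\iota$ on $Q$ are bounded uniformly in $\ell$. Since
$\gamma_\ell\geq0$, Theorem~\ref{thm:piterbarg} bounds the probability in~\eqref{eq:repr} by
$C\e^{-cy^2/\theta^2}$ for $y>0$. Hence there is a constant $L\geq1$ such that the range
$|y|>L\theta^2$ contributes at most $C\e^{-\theta^2}$. We now assume $|y|\leq L\theta^2$.

\emph{Step 2: nondegeneracy.} Let $\mu$ be finitely supported in $Q$. Then
$\int Z_\iota\dd\mu=\ell^{-\alpha/2}\int X\dd\tilde\mu$, where $\tilde\mu$ is the image of $\mu$
under $t\mapsto\ell t$, plus a multiple of the Dirac mass at $0$. Any
$h\in\cC_c^\infty(Q^+)$ vanishes at $0$. Applying Lemma~\ref{lem:lnd} to $\tilde\mu$ and
$\ell^{\alpha/2}h(\cdot/\ell)$, and using~\eqref{eq:scale}, we find that $\sC_\iota$ is
$A$-nondegenerate for $\ell\leq\ell_0$. The same is then true of its limit $\sC_*$.

\emph{Step 3: the perturbation.} The field in~\eqref{eq:repr} has mean $m_0+m$ and covariance
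$\sC_*+K$, where
\[
m_0=-\theta g_0-\frac y\theta\;,\qquad
m=-\theta(\gamma_\ell-g_0)+\iota\,\frac y\theta\,\ell^\alpha\gamma_\ell\;,\qquad
K=\sC_\iota-\sC_*\;.
\]
Choose the exponent $\beta$ of $\cW$ with $\beta\leq\beta_1$. A function satisfying
$|\partial^ih(t)|\leq C|t|^{\beta-|i|}$ for $|i|\leq2$ on a punctured ball belongs to $\cC^\beta$ on
that ball, with a norm controlled by $C$. So (A1) and $\ell^{\beta_j-\alpha}=(\theta/u)^{\nu_j}$ show that
\[
\gamma_\ell-g_0=\sum_{1\leq j<n}(\theta/u)^{\nu_j}g_j+\cO\bigl((\theta/u)^{\nu_n}\bigr)
\qquad\text{in }\cC^\beta([-4,4]^d)
\]
for every $n\geq1$. The function $g_0$ is of class $\cC^2$ on the closure of $Q^+$, and
$\ell^\alpha=(\theta/u)^2$. Therefore $w=(m,K)$ satisfies, for every $N$,
\begin{equation}\label{eq:w}
w=\sum_{\nu\in\cN_\iota,\ 0<\nu<N}u^{-\nu}w_\nu+\cO\bigl(\theta^{C_N}u^{-N}\bigr)
\qquad\text{in }\cW\;.
\end{equation}
The $w_\nu$ depend on $\theta$ and $y$ but not on $u$, and $\|w_\nu\|\leq C_\nu\theta^{C_\nu}$.

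\emph{Step 4: expansion.} Replace $Q_\omega$ by a finite subset $\Gamma$ in~\eqref{eq:repr}.
Apply Theorem~\ref{thm:smooth}, with $f=1_{(0,\infty)}$, mean $m_0$ and covariance $\sC_*$, to
an order so large that the remainder is $\cO(\theta^{C_N}u^{-N})$. Insert~\eqref{eq:w} in the
forms $B_n$, and expand $\e^{-\iota y^2/(2u^2)}$ in powers of $u^{-2}$. The integrand becomes
\[
\e^y\Bigl[\sum_{\nu\in\cN_\iota,\ \nu<N}c_{\nu,\Gamma}(\theta,y)\,u^{-\nu}
+\cO\bigl(\theta^{C_N}u^{-N}\bigr)\Bigr]\;.
\]
The coefficients do not depend on $u$ or $N$, and are bounded by $C_\nu\theta^{C_\nu}$. All
bounds are uniform in $\Gamma$. We integrate over $|y|\leq L\theta^2$, and set $C_1=L+1$.

Now fix $\theta$, and let $\Gamma$ increase to a dense subset of $Q_\omega$. The probabilities
increase to those in~\eqref{eq:repr}. The integrated coefficients are bounded, so along a
diagonal subsequence they all converge. Calling their limits $c^\omega_\nu(\theta)$, we
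obtain~\eqref{eq:block}.

Step 1 applies to $Z$ as well, so
$c^\omega_0(\theta)=\E\sup_{Q_\omega}\e^{\theta Z-\theta^2g_0}+\cO(\e^{-\theta^2})$. By
self-similarity, this expectation equals $\E\sup\e^{Z-g_0}$ over
$\theta^{2/\alpha}Q_\omega$. Changing the measure by the density $\e^{Z(t_0)-g_0(t_0)}$ shows that the
latter does not change when the box is translated by $-t_0$. It thus equals
$\cH(\theta^{2/\alpha}\omega)$.
\end{proof}

\subsection{Arbitrary boxes}

A function of $T$ is called multi-affine if it is affine in each $T_i$. It is then a linear
combination of the monomials $T_J=\prod_{i\in J}T_i$, with $J\subset\{1,\dots,d\}$. Let
$I_\ell P$ be the multi-affine function that agrees with $P$ on $\{\ell,2\ell\}^d$. We have
\begin{equation}\label{eq:interp}
I_\ell P(T)=\sum_JT_J\,\ell^{-|J|}\sum_{\omega\in\{1,2\}^d}n_{J,\omega}\,P(\ell\omega)
\end{equation}
with integers $n_{J,\omega}$ that do not depend on $\ell$.

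\begin{lemma}[Reduction to blocks]\label{lem:local}
Let $R\geq2$. For $\theta\geq1$, $\ell\leq1/(2R)$ and $T\in[1/R,R]^d$,
\[
|P_\iota(T;u)-I_\ell P_\iota(T;u)|\leq Cu^C\e^{-c\theta^2}\;.
\]
\end{lemma}

\begin{proof}
Fix a level $z\geq1$. Consider $\fP\{M_T>z\}$ as a function $U(x)$ of one side $x=T_i$, the other
sides being fixed and at most $R$. We label slabs by their $i$th coordinate. By stationarity,
$U(x+h)-U(x)$ is the probability that $X$ exceeds $z$ in the slab $(0,h]$ but not in the slab
$[-x,0]$. This is nonincreasing in $x$. So $U$ is monotone and midpoint concave, and hence
concave. The same description shows that
\[
0\leq[U(2\ell)-U(\ell)]-[U(x+\ell)-U(x)]\leq\Delta(\ell,z)\qquad\text{for }\ell\leq x\leq R\;,
\]
since the event in question requires exceedances in both $(0,\ell]$ and $[-x,-\ell)$. By
concavity, the slope of $U$ between $2\ell$ and $x\in(2\ell,R]$ lies between these two
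increments divided by $\ell$. Thus on $[2\ell,R]$, the function $U$ is within
$R\Delta(\ell,z)/\ell$ of its affine interpolation at $\ell$ and $2\ell$.

We apply this to one coordinate after the other. Each interpolation multiplies errors by at
most $C/\ell$. Therefore
\begin{equation}\label{eq:local_tail}
|\fP\{M_T>z\}-I_\ell\fP\{M_T>z\}|\leq C\ell^{-d}\Delta(\ell,z)\;.
\end{equation}
Since $\ell^{-1}\leq u^{2/\alpha}$, the case $\iota=1$ follows from Lemma~\ref{lem:pair} with
$z=u$. For $\iota=0$ we use
\begin{equation}\label{eq:laplace}
P_0(T;u)=u\,\e^{-u^2/2}\int_\R\e^{uz}\,\fP\{M_T>z\}\dd z\;.
\end{equation}
By~\eqref{eq:local_tail} and Lemma~\ref{lem:pair}, the range $z\geq1$ contributes an error of at most
\[
Cu^C\exp\Bigl\{\frac{u^2}{2(1+c\ell^\alpha)}-\frac{u^2}2\Bigr\}\leq Cu^C\e^{-c\theta^2/4}\;.
\]
The range $z<1$ contributes at most $C\ell^{-d}\e^{u-u^2/2}$, which is also small enough because
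$\theta\leq u$.
\end{proof}

The coefficients in Proposition~\ref{prop:block} depend on the size of the block, while the
quantity we are interested in does not. The next lemma shows that this forces them to converge.

\begin{lemma}\label{lem:diag}
Let $\mathcal M\subset[0,\infty)$ be locally finite. Suppose that a function $\Phi$ and numbers
$a_\nu(\theta)$, $\nu\in\mathcal M$, satisfy
\begin{equation}\label{eq:hyp}
\Bigl|\Phi(u)-\sum_{\nu<N}a_\nu(\theta)u^{-\nu}\Bigr|
\leq C_N\,\e^{C_1\theta^2}u^{-N}+Cu^{C_2}\e^{-c\theta^2}
\end{equation}
for all $N$, $\theta\geq1$ and $u\geq C_3\theta$, where $C_1,C_2,C_3,c>0$ do not depend on $N$.
Then there are numbers $a_\nu$ such that $a_\nu(\theta)=a_\nu+\cO(\e^{-c\theta^2/2})$ as
$\theta\to\infty$, and $\Phi(u)\sim\sum_\nu a_\nu u^{-\nu}$.
\end{lemma}

\begin{proof}
Fix $\nu\in\mathcal M$. Choose $\eta>0$ with $\eta(C_2+\nu)\leq c/2$, and then $N$ with
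$\eta(N-\nu)\geq2C_1+c$. Let $\theta$ be large and $\theta\leq\theta'\leq\theta+1$. We
apply~\eqref{eq:hyp} to $\theta$ and to $\theta'$, with $u=x\e^{\eta\theta^2}$ and $x\in[1,2]$.
Subtracting gives
\[
\Bigl|\sum_{\nu'<N}\bigl[a_{\nu'}(\theta)-a_{\nu'}(\theta')\bigr]
\e^{-\eta\nu'\theta^2}x^{-\nu'}\Bigr|
\leq C_N'\bigl(\e^{(2C_1-\eta N)\theta^2}+\e^{(\eta C_2-c)\theta^2}\bigr)\;.
\]
The finitely many functions $x^{-\nu'}$ are linearly independent on $[1,2]$. So each
coefficient on the left is bounded by a constant times the right-hand side. For $\nu'=\nu$ this
yields $|a_\nu(\theta)-a_\nu(\theta')|\leq C_\nu\e^{-c\theta^2/2}$, and the first claim follows
by summation.

Given $N_0>0$, take $\theta^2=q\log u$ with $q=2(N_0+C_2)/c$, and $N=N_0+C_1q$. Both error terms
in~\eqref{eq:hyp} are then $\cO(u^{-N_0})$, and so is each difference $a_\nu(\theta)-a_\nu$.
\end{proof}

We are now in a position to prove the first main result.

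\begin{theorem}[Complete expansion on a box]\label{thm:box}
Let $X$ be admissible of index $\alpha\in(0,2)$. There are real numbers $\cL_{J,\nu}$, for
$J\subset\{1,\dots,d\}$ and $\nu\in\cN$, such that for every $N$, as $u\to\infty$,
\[
\fP\Bigl\{\sup_{[0,T]}X>u\Bigr\}=\sum_JT_J\sum_{\nu\in\cN,\ \nu<N}\cL_{J,\nu}\,
\rho_{2|J|/\alpha-\nu}(u)+\cO\bigl(u^{2d/\alpha-N}\Psi(u)\bigr)\;,
\]
locally uniformly in $T\in(0,\infty)^d$. The numbers $\cL_{J,\nu}$ depend only on the functions
$g_j$. Moreover,
\begin{equation}\label{eq:HS}
\cH(S,\dots,S)=\sum_J\cL_{J,0}\,S^{|J|}+\cO(\e^{-cS^\alpha})\qquad\text{as }S\to\infty\;,
\end{equation}
and in particular $\cL_{\{1,\dots,d\},0}=\cH$.
\end{theorem}

\begin{proof}
Let $k_J=2|J|/\alpha$, and let $P_{\iota,J}(u)=\sum_\omega n_{J,\omega}P_\iota(\omega;u)$ be the
coefficient of $T_J$ in $I_1P_\iota$. We have $I_1I_\ell=I_\ell$. Lemma~\ref{lem:local} at the
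points $T\in\{1,2\}^d$, together with~\eqref{eq:interp}, thus gives
\begin{equation}\label{eq:PJ}
P_{\iota,J}(u)=(u/\theta)^{k_J}\sum_\omega n_{J,\omega}P_\iota(\ell\omega;u)
+\cO\bigl(u^C\e^{-c\theta^2}\bigr)\;.
\end{equation}
Using Lemma~\ref{lem:local} and~\eqref{eq:PJ} with a small fixed $\ell$, we obtain
\begin{equation}\label{eq:affine}
P_\iota(T;u)=\sum_JT_J\,P_{\iota,J}(u)+\cO(\e^{-cu^2})\;,
\end{equation}
locally uniformly in $T$.

By~\eqref{eq:PJ} and Proposition~\ref{prop:block}, the function $u^{-k_J}P_{\iota,J}(u)$
satisfies~\eqref{eq:hyp} with $\mathcal M=\cN_\iota$ and
\[
a_{J,\nu}(\theta)=\theta^{-k_J}\sum_\omega n_{J,\omega}\,c^\omega_\nu(\theta)\;.
\]
By Lemma~\ref{lem:diag}, it has an asymptotic expansion in the powers $u^{-\nu}$,
$\nu\in\cN_\iota$. For $\iota=0$, this defines the numbers $\cL_{J,\nu}$ through
\begin{equation}\label{eq:exp0}
P_{0,J}(u)\sim\sum_{\nu\in\cN}\cL_{J,\nu}\,u^{k_J-\nu}\;.
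\end{equation}
For $\iota=1$, we use~\eqref{eq:rho_exp} to rewrite the expansion, term by term, as
\begin{equation}\label{eq:exp1}
\sum_\omega n_{J,\omega}\,\fP\{M_\omega>u\}=\frac{\varphi(u)}u\,P_{1,J}(u)
\sim\sum_{\nu\in\cN_1}\tilde\cL_{J,\nu}\,\rho_{k_J-\nu}(u)\;.
\end{equation}

We now apply the transform~\eqref{eq:laplace} to~\eqref{eq:exp1}. The left-hand side becomes
$P_{0,J}(u)$. By~\eqref{eq:rho_laplace}, $\rho_k$ becomes $u^k$. A remainder which is
$\cO(z^{-N}\varphi(z))$ for $z\geq1$ and $\cO(\e^{-z/2})$ for $z<1$ becomes $\cO(u^{1-N})$.
Hence $P_{0,J}(u)\sim\sum_{\nu\in\cN_1}\tilde\cL_{J,\nu}u^{k_J-\nu}$. Comparing
with~\eqref{eq:exp0}, we see that $\tilde\cL_{J,\nu}=\cL_{J,\nu}$ for $\nu\in\cN$, and that the other
$\tilde\cL_{J,\nu}$ vanish. The expansion in the theorem follows from~\eqref{eq:affine}
and~\eqref{eq:exp1}.

The numbers $c_\nu^\omega(\theta)$ were built from the $g_j$, the truncation constant $L$ and a
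sequence of finite sets. The last two can be chosen in the same way for two fields with the
same $g_j$, so these fields have the same $\cL_{J,\nu}$. Finally, let $S=\theta^{2/\alpha}$.
Since interpolation is exact at the nodes,
$\sum_Ja_{J,0}(\theta)S^{|J|}=c_0^{(1,\dots,1)}(\theta)$. Now~\eqref{eq:HS} follows from the last
claim of Proposition~\ref{prop:block} and the rate of convergence in Lemma~\ref{lem:diag}.
\end{proof}

\begin{corollary}[The second term]\label{cor:second}
Let $k=2d/\alpha$ and $|D|=T_1\cdots T_d$. Then
\[
\fP\{M_T>u\}=|D|\,\cH\,\rho_k(u)\bigl[1+\cO\bigl(u^{-\min\{\nu_1,\,2/\alpha\}}\bigr)\bigr]\;.
\]
If $\alpha<1$ and $\beta_1>2\alpha$, then
\[
\fP\{M_T>u\}=|D|\,\cH\,u^k\,\Psi(u)\Bigl[1-\frac{k(k-3)}{2u^2}+o(u^{-2})\Bigr]\;.
\]
\end{corollary}

\begin{proof}
In Theorem~\ref{thm:box}, every term other than the leading one has $\nu\geq\nu_1$ or
$|J|\leq d-1$. Under the additional assumptions, both $\nu_1$ and $2/\alpha$ exceed $2$. It then
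suffices to apply~\eqref{eq:rho_exp} to $\rho_k$ and to $\rho_0=\Psi$.
\end{proof}

\begin{remark}
The additional assumptions hold for Mat\'ern fields with $\alpha<1$ and for the fractional
Ornstein--Uhlenbeck process with $H<\frac12$, since $\beta_1=2$ in both cases. For these fields,
the relative error in~\eqref{eq:pickands} is exactly of order $u^{-2}$, unless $k=3$.
\end{remark}

\section{The case of a curved boundary}
\label{sec:curved}

\subsection{General boundaries}

We now take $d=1$, and let the level vary in time. Equivalently, we consider the process $X/b$,
whose variance has a unique maximum. Let $\cN'$ be the set of finite sums of the numbers
$2$, $2/\alpha$, $4/\alpha-2$ and $\nu_j$.

\begin{theorem}[Complete expansion for a curved boundary]\label{thm:curved}
Let $X$ be admissible of index $\alpha\in(0,2)$ on $\R$. Let $b\in\cC^\infty([-T,T])$ satisfy
$b(0)=1$, $b''(0)>0$ and $b(t)>1$ for $t\neq0$. There are real numbers $a_\nu$, $\nu\in\cN'$,
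such that for every $N$, as $u\to\infty$,
\[
\fP\bigl\{\exists\,t\in[-T,T]:X(t)>u\,b(t)\bigr\}
=u^{2/\alpha-1}\Psi(u)\Bigl[\sum_{\nu<N}a_\nu u^{-\nu}+\cO(u^{-N})\Bigr]\;.
\]
The leading coefficient is $a_0=\cH\sqrt{2\pi/b''(0)}$.
\end{theorem}

\begin{proof}
Let $\cE=\{t\in[-T,T]:X(t)>ub(t)\}$. Take $\theta\geq1$ and $u\geq C_3\theta$ with $C_3$ large,
and define $\ell$ by~\eqref{eq:theta}. Since $\alpha<2$, we have $\ell\leq\theta/u$. We also have
$b(t)\geq1+ct^2$. By Theorem~\ref{thm:piterbarg} and Lemma~\ref{lem:pair}, outside an event of
probability at most $Cu^C\e^{-u^2/2-c\theta^2}$, the set $\cE$ lies in
$[-\theta/u,\theta/u]$ and has diameter at most $\ell$.

If such a set is nonempty and $\omega\in\{1,2\}$, then the set of $x$ for which
$x+\ell[1,1+\omega]$ meets $\cE$ is an interval. This interval has length
$\omega\ell+\operatorname{diam}\cE$, and is contained in $[-4\theta/u,4\theta/u]$. Taking the
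difference of the two lengths, we obtain
\[
1_{\{\cE\neq\emptyset\}}=\frac1\ell\int_{-4\theta/u}^{4\theta/u}
\Bigl[1_{\{\cE\cap(x+\ell[1,3])\neq\emptyset\}}
-1_{\{\cE\cap(x+\ell[1,2])\neq\emptyset\}}\Bigr]\dd x\;.
\]
On the exceptional event, the right-hand side is still bounded by $Cu^{2/\alpha}$. Setting
$x=z/u$ and using stationarity, we get
\begin{equation}\label{eq:curved_loc}
\fP\{\cE\neq\emptyset\}=\frac1{u\ell}\int_{-4\theta}^{4\theta}\bigl[p_2(z)-p_1(z)\bigr]\dd z
+\cO\bigl(u^C\e^{-u^2/2-c\theta^2}\bigr)\;,
\end{equation}
where $p_\omega(z)=\fP\{\exists\,t\in Q_\omega:X(\ell t)>u\,b(z/u+\ell t)\}$.

The quantity $u\,p_\omega(z)/\varphi(u)$ is given by~\eqref{eq:repr} with $\iota=1$, except
that the mean of the field contains the additional term
\[
-\frac{u^2}\theta\bigl[b(z/u+\ell t)-1\bigr]
\sim-\frac1\theta\sum_{n\geq2}\frac{b^{(n)}(0)}{n!}\,u^{2-n}(z+u\ell t)^n\;.
\]
Here $u\ell=\theta^{2/\alpha}u^{1-2/\alpha}\leq\theta$ and $|z|\leq4\theta$. So this expansion
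holds in $\cC^2(Q^+)$, and the remainder after the terms $n<n_0$ is
$\cO(\theta^{n_0}u^{2-n_0})$.

The additional term is nonpositive, so Step 1 of the proof of Proposition~\ref{prop:block} is
unchanged, and so is Step 2. In Step 3, we add the constant $-b''(0)z^2/(2\theta)$ to $m_0$, and
the rest of the additional term to $m$. The new terms in~\eqref{eq:w} are multiples of
\[
u^{-i_1}(u\ell)^{i_2}z^{i_3}t^{i_2}\;,\qquad
(i_1,i_2)\neq(0,0)\;,\qquad i_1+i_2+i_3\text{ even}\;.
\]
They are of order $u^{-\nu}$ with $\nu=i_1+i_2(2/\alpha-1)>0$, with coefficients bounded by
powers of $\theta$.

We carry out Step 4, integrating over both $y$ and $z$ before letting $\Gamma$ increase. The
forms $B_n$ depend on $z$ only through $z^2$. Hence all terms containing an odd power of $z$
cancel. In the remaining terms the total value of $i_1+i_2$ is even. The corresponding exponent is then
a sum of the numbers $2$, $2/\alpha$ and $4/\alpha-2$, so only exponents in $\cN'$ occur.

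Since $(u\ell)^{-1}=\theta^{-2/\alpha}u^{2/\alpha-1}$, it follows from~\eqref{eq:curved_loc}
that
\[
\Phi(u)=u^{1-2/\alpha}\,\frac u{\varphi(u)}\,\fP\{\cE\neq\emptyset\}
\]
satisfies~\eqref{eq:hyp} with $\mathcal M=\cN'$. Lemma~\ref{lem:diag} gives the expansion. We
may replace $\varphi(u)/u$ by $\Psi(u)$, since their ratio has an expansion in powers of $u^{-2}$.
With $S=\theta^{2/\alpha}$, the coefficient of order zero is
\[
a_0(\theta)=\frac{\cH(2S)-\cH(S)}S\int_{-4\theta}^{4\theta}\e^{-b''(0)z^2/2}\dd z
+\cO\bigl(\theta\e^{-\theta^2}\bigr)\;,
\]
which converges to $\cH\sqrt{2\pi/b''(0)}$.
\end{proof}

\subsection{Fractional Brownian motion with drift}

Let $W^H$ be an fBm, normalised by $\Var W^H_t=t^{2H}$.

\begin{corollary}[Ruin probability for fBm]
Let $H\in(0,1)$, $v>0$ and $u=\bigl(\frac x{1-H}\bigr)^{1-H}\bigl(\frac vH\bigr)^H$. As
$x\to\infty$,
\[
\fP\Bigl\{\sup_{t\geq0}\bigl(W^H_t-vt\bigr)>x\Bigr\}\sim u^{1/H-1}\Psi(u)\sum_\nu a_\nu u^{-\nu}
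\]
in the sense of asymptotic series. Here $\nu$ runs over the finite sums of $2$, $1/H$ and
$2/H-2$, the $a_\nu$ depend only on $H$, and
$a_0=2^{-1/(2H)}\cH_{2H}\sqrt{2\pi/(H(1-H))}$.
\end{corollary}

\begin{proof}
The Lamperti transform $X(s)=\e^{-Hs}W^H_{\e^s}$ is stationary, with covariance
\[
r(s)=\cosh(Hs)-\tfrac12\bigl(2\sinh(|s|/2)\bigr)^{2H}\;.
\]
It satisfies (A1) with $\alpha=2H$ and $g_0(s)=\frac12|s|^{2H}$. The other exponents are $2i$ and
$2H+2i$ for $i\geq1$, so the $\nu_j$ are sums of $1/H$ and $2/H-2$. Let $\chi$ be a smooth
cut-off equal to $1$ near $0$. The function $r$ and its derivatives decay exponentially, and
$r+\frac12\chi|s|^{2H}$ has three integrable derivatives. The spectral density is therefore
$c|\xi|^{-1-2H}+\cO(|\xi|^{-3})$ with $c>0$, which gives (A2).

The inequality $W^H_t>x+vt$ at $t=\e^s$ reads $X(s)>u\,b(s-s_0)$, where
\[
\e^{s_0}=\frac{Hx}{(1-H)v}\;,\qquad b(s)=(1-H)\e^{-Hs}+H\e^{(1-H)s}\;.
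\]
By stationarity we may take $s_0=0$. The function $b$ is strictly convex, with $b(0)=1$,
$b'(0)=0$ and $b''(0)=H(1-H)$. In particular $b(s)\geq1+c|s|$ for $|s|\geq1$. Applying
Theorem~\ref{thm:piterbarg} on unit intervals and summing, we find that the range $|s|>1$
contributes $\cO(\e^{-(1+c)u^2/2})$. Theorem~\ref{thm:curved} applies on $[-1,1]$, with
$\cH=2^{-1/(2H)}\cH_{2H}$.
\end{proof}

\begin{remark}
The coefficient $a_0$ is the one found in~\cite{HP,Narayan}. For $H=\frac12$ we have
$a_0=\sqrt{2\pi}$ and only even exponents occur. This agrees with the exact value
$\e^{-2vx}=\e^{-u^2/2}$ of the ruin probability for Brownian motion.
\end{remark}

\end{document}
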